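\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\fp{\mathfrak p}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{A stable icosahedral quasicrystal\\ in the Swift--Hohenberg equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and set up}

The Swift--Hohenberg (SH) equation
\begin{equation}\label{SH}
u_t=\alpha u+\beta u^2-u^3-(\Delta+1)^2u
\end{equation}
is the standard model of a medium with one preferred wavelength \cite{SH}. Two basic questions about it are which bounded solutions the stationary equation
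\begin{equation}\label{stat}
(\Delta+1)^2u-\alpha u-\beta u^2+u^3=0
\end{equation}
has in $\R^n$, and which of them are stable. Kolonitskii, Lerman and Nazarov \cite{KLN} constructed families of periodic solutions for $\alpha<0$ and $n\le7$. They left stability aside, and pointed out how little is known for $n\ge3$.

We are concerned with quasicrystals, that is, quasiperiodic solutions whose diffraction pattern has a symmetry that no lattice has. Their construction involves small divisors. In the plane, approximate solutions were found by Iooss and Rucklidge \cite{IR} and exact ones by Braaksma, Iooss and Stolovitch \cite{BIS}. Melbourne, Rademacher, Rink and Zelik \cite{MRRZ} obtained time-dependent quasicrystals, including icosahedral ones in $\R^3$. None of these papers proves stability, and in \cite{IR} the planar solutions are described as ``almost certainly unstable''.

Stable quasicrystals are usually sought in richer models. Icosahedral superpositions of thirty waves appear in the Landau theories of Alexander and McTague \cite{AM} and Bak \cite{Bak}. To stabilize quasicrystals one adds terms of higher order \cite{Bak}, an angle-dependent coupling \cite{MNT} or, most often, a second length scale \cite{MT,LP,SAKR}. These studies are formal or numerical. We know of no stable quasicrystal for the equation \eqref{SH} itself, even at the formal level.

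In this paper we prove that no such modification is needed. \emph{In $\R^3$, for every sufficiently small $\alpha>0$, the SH equation has an icosahedral quasicrystal which is linearly and nonlinearly stable in the whole space.} This holds for the purely cubic equation, $\beta=0$, and more generally for $|\beta|\le b_0\sqrt\alpha$. No exceptional parameter values are removed, and no symmetry is imposed on perturbations. The precise statements are Theorems \ref{T:exist}, \ref{T:lin} and \ref{T:nonlin}. Stability is meant in the dynamical sense: the solution is not a global minimizer of the energy.

The leading term is explicit. Let $\tau=(1+\sqrt5)/2$, and let $R$ be the set of thirty unit vectors obtained by cyclic permutations of coordinates from
$$
(\pm1,0,0),\qquad \tfrac12(\pm\tau,\pm1,\pm\tau^{-1}).
$$
We call them {\bf roots}. Put
\begin{equation}\label{U0}
U^0(x)=\sum_{r\in R}a_re^{ir\cdot x},\qquad a_r=\zeta^{f(r)},\quad \zeta=e^{4\pi i/5},\quad f(r)=8r_1r_2r_3\in\{0,\pm1\}.
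\end{equation}
The solution is close to $\sqrt{\alpha/\mu}\,U^0$, where $\mu=87-12\tau$.

The mechanism is three-dimensional. In the plane, four unit vectors with zero sum form two opposite pairs. In space they need not, and $R$ contains thirty quadruples that do not. The phases in \eqref{U0} make each of these four-wave resonances lower the energy. For periodic patterns the role of such resonances is known from \cite{CK}; see also the simulations in \cite{SYUO}.

Section \ref{S:aux} collects the properties of $R$ and $U^0$.

Section \ref{S:second} contains the central step. We show that the second variation at $U^0$ is positive, apart from six neutral directions. All other waves of unit length have to be taken into account, since the quasicrystal scatters them into one another.

In Section \ref{S:exist} we use this positivity to construct an exact solution by a Newton method. Factoring out the derivatives of an approximate solution is an idea of Kozlov \cite{Kozlov} and Moser \cite{Moser}, and the exponential weights follow Combes and Thomas \cite{CT}.

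In Section \ref{S:stab} we prove stability. Perturbations decay diffusively, as they do for rolls \cite{Sch}.

The Appendix contains an arithmetic lemma on scattered waves. All computations in the paper can be checked by hand.

\section{Auxiliary statements}\label{S:aux}

The set $R$ is the root system of type $H_3$, see \cite[Ch.~2]{Hum}. Its symmetry group is $I\times\{\pm1\}$, where the icosahedral rotation group $I\cong A_5$ is transitive on $R$. The vectors $e_3$, $(1,1,1)$ and $(1,\tau,0)$ span rotation axes of orders $2$, $3$ and $5$. A plane through the origin orthogonal to a rotation axis is called {\bf symmetric}. The roots in it form a square, a regular hexagon or a regular decagon, respectively. Any two non-parallel roots span a symmetric plane. Also, $R$ splits into five {\bf frames} congruent to $\{\pm e_1,\pm e_2,\pm e_3\}$.

Let $K=\mathbb Q(\sqrt5)$ and $\cO=\mathbb Z[\tau]$, and let $*$ denote the conjugation of $K$. Recall that $\cO$ is a principal ideal domain. Since $\tau r$ is a sum of two roots for every $r\in R$, the group generated by $R$ is
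$$
M=\cO^3+\cO r_0,\qquad r_0=\tfrac12(\tau,1,\tau^{-1}).
$$
It is dense in $\R^3$, and $|m|^2\in\cO$ for $m\in M$. The determinant of an $\cO$-basis of $M$ is $\frac12$ times a unit. The vectors $\mathbf m=(m,m^*)$, $m\in M$, form a lattice in $\R^6$. We write
$$
\|m\|=|m|+|m^*|,\qquad \la m=1+\|m\|.
$$

\begin{lemma}\label{L:M}
\begin{enumerate}
\item The solutions $y\in\cO^3$ of $|y|^2=4$ are the vectors of $2R$ and the odd permutations of $(\pm\tau,\pm1,\pm\tau^{-1})$. The unit vectors of $M$ are exactly the roots.
\item If $x\in K^3$, $|x|^2\in\cO$ and $2x\cdot M\subset\cO$, then $x\in M$.
\item $|m|\ge\|m\|^{-1}$ for $m\in M\setminus\{0\}$.
\item If $w\in\C^6$ and $\mathbf r\cdot w=0$ for all roots $r$ outside some affine plane, then $w=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. We have $|y_j|,|y_j^*|\le2$, so $y_j\in\{0,\pm1,\pm2,\pm\tau,\pm\tau^{-1}\}$. This gives the list. The odd permutations are not multiples of $2r_0$ modulo $2\cO^3$, so they are not in $2M$.

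2. Let $L$ be a free $\cO$-module of rank three on which $|\cdot|^2$ takes values in $\cO$. For a basis $(x_j)$ of $L$ the number $\frac12\det(2x_i\cdot x_j)$ belongs to $\cO$. For $L=M$ it is a unit, so $M+\cO x$ cannot be larger than $M$.

3. The number $|m|^2|m^*|^2$ is a positive integer.

4. It suffices to show that $\mathbf r\cdot w=0$ for every root $r$ in the plane. If the plane misses the origin, use $-r$. Otherwise take a root outside the plane which is not orthogonal to $r$. Together with $r$ it lies in a hexagon or a decagon of roots. So $r$ is a vertex of a regular triangle or pentagon of roots with zero sum, whose other vertices are outside the plane.
\end{proof}

A {\bf quartet} is an unordered quadruple $D$ of roots with zero sum, no two of which are opposite. We put $a_D=\prod_{r\in D}a_r$.

\begin{lemma}\label{L:quartets}
A quartet consists of distinct roots. Two roots lie in a common quartet if and only if their angle is $72^\circ$, $120^\circ$ or $144^\circ$, and this quartet is unique. Each root lies in four quartets. For two of them $a_D=\zeta$, and for the other two $a_D=\bar\zeta$.
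\end{lemma}

\begin{proof}
Consider a quartet containing $e_1$. The doubled first coordinates of the other three roots belong to $\{0,\pm1,2,\pm\tau,\pm(\tau-1)\}$ and add up to $-2$. So they are $(-1,-1,0)$ or $(-\tau,-1,\tau^{-1})$. The first case is impossible: the last root would be $\pm e_2$ or $\pm e_3$, while the last two coordinates of the sum of the other two lie in $\{0,\pm\tau^{\pm1}\}$. In the second case we get exactly four quartets,
\begin{equation}\label{D}
e_1,\quad \tfrac12(-\tau,\,s,\,t\tau^{-1}),\quad \tfrac12(-1,\,s\tau^{-1},\,-t\tau),\quad \tfrac12(\tau^{-1},\,-s\tau,\,t),\qquad s,t=\pm1 .
\end{equation}
By transitivity this proves everything except the statement on $a_D$.

On \eqref{D} the function $f$ takes the values $0,-st,st,-st$, with sum $-st$. Cyclic permutations and sign changes of the coordinates multiply $f$ by a constant $\pm1$. This settles the roots $\pm e_j$. These maps are transitive on the other $24$ roots. Hence such a root $r$ occupies each of the last three places in an image of \eqref{D}, and the sums of $f$ over these three quartets are $f(r)$, $-f(r)$, $f(r)$. The fourth quartet consists of $r$ and the roots obtained from $r$ by two sign changes. Here the sum is $4f(r)\equiv-f(r)\pmod 5$.
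\end{proof}

\begin{lemma}\label{L:sym}
For each $g\in I$ there is a character $\chi_g$ of $M$ such that $a_{gr}=\chi_g(r)a_r$ for all $r\in R$.
\end{lemma}

\begin{proof}
Such $g$ form a group. It contains the maximal subgroup $A_4$ that preserves $f$. So it is enough to consider the half-turn $g$ about $r_0$. We reduce modulo $\sqrt5$. The residue field is $\mathbb F_5$, with $\tau\equiv3$ and $r_0\equiv(4,3,1)$. The product of the coordinates of $g(x,y,z)$ is
$$
(x+4y+3z)(4x+2y+z)(3x+y+z)\equiv xyz+(x^2+y^2+z^2)(2x+3y+3z).
$$
Thus $f(gr)-f(r)$ modulo $5$ is the restriction of a homomorphism $M\to\mathbb F_5$.
\end{proof}

We write $W_m$ for the coefficients of a series $W=\sum_{m\in M}W_me^{im\cdot x}$. A root $r$ is the sum of $3\cdot30-3$ ordered triples containing an opposite pair, and of $4\cdot6$ triples coming from quartets. Since $\re\zeta=-\tau/2$, Lemma \ref{L:quartets} gives
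\begin{equation}\label{amp}
\big((U^0)^3\big)_r=(87-12\tau)a_r=\mu a_r,\qquad r\in R.
\end{equation}

Finally, we substitute $u=\varepsilon U$, $\alpha=\mu\varepsilon^2$, $\beta=\varepsilon b$ and put $\omega(\xi)=(1-|\xi|^2)/\varepsilon$. We use the same letter for the Fourier multiplier with this symbol. Equation \eqref{stat} becomes
\begin{equation}\label{F}
F(U):=\omega^2U-\mu U-bU^2+U^3=0.
\end{equation}
In Sections \ref{S:second} and \ref{S:exist}, $c$ and $C$ denote positive absolute constants.

\section{Second variation at the leading term}\label{S:second}

Put $V^0=3(U^0)^2-\mu$. For $X\subset\R^3$ contained in a coset of $M$, let $H_X$ be the Hermitian matrix $(V^0_{x-y})_{x,y\in X}$. Its quadratic form is the mean value of $V^0|h|^2$, where $h$ is a trigonometric polynomial with frequencies in $X$.

\subsection{Perturbations of the thirty waves}

\begin{lemma}\label{L:HR}
The matrix $H_R$ is nonnegative. Its kernel consists of the vectors $(a_r\,\mathbf r\cdot w)_{r\in R}$, $w\in\C^6$.
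\end{lemma}

\begin{proof}
It suffices to consider real functions $h=\sum a_r\psi_re^{ir\cdot x}$. Then $\psi=s+i\theta$, where $s$ is an even and $\theta$ an odd real function on $R$. For $A\subset R$ we write $\psi_A=\sum_{r\in A}\psi_r$, and similarly for $s$ and $\theta$.

The mean of $3(U^0)^2h^2$ is the sum of $3a_{r^1}a_{r^2}a_{r^3}a_{r^4}\psi_{r^1}\psi_{r^2}$ over ordered quadruples of roots with zero sum. The quadruples made of two opposite pairs contribute
$$
3\Big(30\sum|\psi_r|^2+2\psi_R^2-2\sum|\psi_r|^2-\sum\psi_r^2\Big)=81|s|^2+87|\theta|^2+6s_R^2 .
$$
Since $\sum_{D\ni r}a_D=-2\tau$, the quartets contribute
$$
6\sum_Da_D\Big(\psi_D^2-\sum_{r\in D}\psi_r^2\Big)=6\sum_D\re(a_D\psi_D^2)+12\tau(|s|^2-|\theta|^2).
$$
Hence the mean of $V^0h^2$ equals
\begin{equation}\label{hess}
(24\tau-6)|s|^2+6s_R^2+6\sum_D\re(a_D\psi_D^2).
\end{equation}
As $|a_D|=1$ and $\re a_D=-\tau/2$, we have
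$$
\re(a_D\psi_D^2)=\frac\tau2\Big(\theta_D-\frac2\tau s_D\im a_D\Big)^2-\frac2\tau s_D^2 .
$$
If $r$ and $r'$ lie in different frames, exactly one of $\pm r'$ shares a quartet with $r$. Since $s$ is even,
$$
\sum_Ds_D^2=4|s|^2+\frac12\Big(s_R^2-\sum_{\text{frames }A}s_A^2\Big)\le4|s|^2+\frac12s_R^2 .
$$
So \eqref{hess} is at least
$$
(42-24\tau)|s|^2+\Big(6-\frac6\tau\Big)s_R^2+3\tau\sum_D\Big(\theta_D-\frac2\tau s_D\im a_D\Big)^2,
$$
and $42-24\tau>3$. Thus $H_R\ge0$, and the kernel is given by $s=0$ and $\theta_D=0$ for all $D$.

These equations hold for $\theta_r=\mathbf r\cdot w$, $w\in\R^6$. In the natural orthonormal basis of the $15$-dimensional space of odd functions, the form $\sum_D\theta_D^2$ has a matrix $\Gamma$ with diagonal entries $4$. Each row has twelve further nonzero entries, equal to $\pm1$. Therefore
$$
\operatorname{rank}\Gamma\ge\frac{(\operatorname{tr}\Gamma)^2}{\operatorname{tr}\Gamma^2}=\frac{3600}{420}>8,
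$$
and there are no other solutions.
\end{proof}

\begin{remark}
For a set of wave vectors without quartets, the same computation gives $-6|s|^2+6s_R^2$ in place of \eqref{hess}. This form is indefinite except for rolls, which is why planar quasipatterns are expected to be unstable.
\end{remark}

\subsection{Other waves of unit length}

We have $V^0_0=90-\mu=3+12\tau$. The other coefficients $V^0_q$ vanish unless $q\in\cS:=(R+R)\setminus\{0\}$. Two different pairs of roots with the same nonzero sum give a quartet. So by Lemma \ref{L:quartets} there are three kinds of vectors in $\cS$:
\begin{itemize}
\item the vectors $q\in2R$, with $|V^0_q|=3$;
\item {\bf light} vectors $q\in\tau^{-1}R\cup R\cup\tau R$, which are sums of two pairs, with $|V^0_q|=6|1+\zeta|=6/\tau$;
\item {\bf heavy} vectors, which are sums of one pair, with $|q|^2\in\{2,\,3,\,2+\tau,\,3-\tau\}$ and $|V^0_q|=6$.
\end{itemize}

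\begin{lemma}\label{L:geom}
Let $k\in\R^3\setminus M$, and let $X$ be the set of unit vectors in $k+M$. Then either $X$ is a translate of a coplanar subset of $R$, or
\begin{equation}\label{deg}
\sum_{y\in X\setminus\{x\}}|V^0_{x-y}|\le6\,(3+\tau^{-1})\qquad\text{for all }x\in X.
\end{equation}
\end{lemma}

This lemma is proved in the Appendix.

\begin{corollary}\label{C:HX}
For all such sets $X$ we have $H_X\ge c$ on finitely supported vectors.
\end{corollary}

\begin{proof}
In the first case $H_X$ is one of finitely many principal submatrices of $H_R$. It is positive definite by Lemma \ref{L:HR} and part 4 of Lemma \ref{L:M}. In the second case diagonal dominance gives $H_X\ge3+12\tau-6(3+\tau^{-1})=6\tau-9>0$.
\end{proof}

\subsection{Arbitrary waves}

From now on we work on the Fourier side. Let $\Xi$ be either a coset $k+M$ with the counting measure, or $\R^3$ with the Lebesgue measure. Norms and scalar products without subscripts are those of $L_2(\Xi)$. Multiplication by $W$ becomes the convolution $(W*h)(\xi)=\sum_mW_mh(\xi-m)$.

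Let $\varepsilon<1/4$ and $P=\{p\in\Xi:|p|\le\varepsilon\}$. The {\bf clusters} $p+R$, $p\in P$, are disjoint, and $|\omega|\le3$ on them. Let $\Omega=0$ on $P+R$ and $\Omega=\omega^2$ elsewhere. Let $\Pi_0$ be the orthogonal projection onto $\ker H_R$. Let $\Pi$ act as $\Pi_0$ on each cluster and as zero outside $P+R$.

\begin{lemma}\label{L:gap}
For small $\varepsilon$ and every $\Xi$, the operator $Th=\Omega h+V^0*h+\Pi h$ satisfies $T\ge c$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:HR}, part 4 of Lemma \ref{L:M} and compactness of the sphere, the matrices
\begin{equation}\label{limits}
H_R+\Pi_0,\qquad H_R+\operatorname{diag}\big(4(r\cdot e)^2\big),\quad |e|=1,
\end{equation}
are uniformly positive. Let $2c_0>0$ be a lower bound for them and for the matrices in Corollary \ref{C:HX}.

Fix $\Lambda=\{m\in M:\|m\|\le N\}$. We claim that for $\varepsilon<\varepsilon(N)$ and every $k\in\R^3$, the restriction of the matrix of $T$ to $k+\Lambda$ is at least $c_0$.

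Otherwise there are $\varepsilon_j\to0$, points $k_j$ and unit vectors $h_j$ on $k_j+\Lambda$ with $(Th_j,h_j)<c_0$. We pass to subsequences freely. The vectors $h_j(k_j+\cdot)$ converge to a unit vector $h$ on $\Lambda$. The norms $\|\omega h_j\|$ are bounded. Hence $k_j\to k$, and $h(m)=0$ unless $|k+m|=1$. We regard $h$ as a vector on the set $X$ of unit vectors of $k+M$. Then $(V^0*h_j,h_j)\to(H_Xh,h)$, which is a contradiction if $k\notin M$.

If $k\in M$, then $X=R$. Put $p_j=k_j-k$. If $|p_j|\le\varepsilon_j$, then $p_j+R$ is a cluster and $\liminf(\Pi h_j,h_j)\ge(\Pi_0h,h)$. If $|p_j|>\varepsilon_j$, then $p_j+R$ meets no cluster for large $j$. With $e=\lim p_j/|p_j|$ we get $\liminf\Omega(p_j+r)\ge4(r\cdot e)^2$. In both cases \eqref{limits} gives a contradiction, and the claim follows.

Now apply the claim to the restriction of a function $h$ on $\Xi$ to $k+\Lambda$, integrate over $k\in\Xi$ and divide by $|\Lambda|$. We obtain $T_\Lambda\ge c_0$, where $T_\Lambda$ arises from $T$ on multiplying each entry $T(\xi,\xi+n)$ by $|\Lambda\cap(\Lambda+n)|/|\Lambda|$. The off-diagonal entries of $T$ are uniformly bounded and vanish for $n\notin\cS$. So $\|T-T_\Lambda\|\le c_0/2$ for a large $N$ independent of $\varepsilon$.
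\end{proof}

\section{Construction of the quasiperiodic entire solution}\label{S:exist}

For $0\le\sigma\le1$ we use the norms
$$
\|W\|_\sigma=\sum_{m\in M}\la m^3e^{\sigma\|m\|}|W_m|,\qquad \tn W_\sigma=\|W\|_\sigma+\|\omega W\|_\sigma .
$$
The first one is submultiplicative. For a real function $U$ put
$$
E=F(U),\qquad V=3U^2-2bU-\mu,\qquad L_Uh=\omega^2h+V*h,\qquad Z_m=U_m\mathbf m\in\C^6,
$$
and let $Z^0_m=U^0_m\mathbf m$. Multiplication of the coefficients by $\mathbf m$ is a derivation, so
\begin{equation}\label{deriv}
\omega(m)^2Z_m+(V*Z)_m=E_m\mathbf m .
\end{equation}

\subsection{Coercivity at an approximate solution}

In this subsection $\varepsilon$ is small, and we assume that
\begin{equation}\label{hyp}
\tn{U-U^0}_\sigma+|b|\le\delta,\qquad \|E\|_\sigma\le\delta\eta,\qquad 0\le\eta\le1,\qquad\delta\le1.
\end{equation}
For $w\in L_2(P;\C^6)$, extended by zero, put $(Z*w)(\xi)=\sum_mZ_m\cdot w(\xi-m)$. The functions $Z^0*w$ fill the range of $\Pi$, and $c\|w\|\le\|Z^0*w\|\le C\|w\|$. Let $\cV=\ker\Pi$. For pairs $Y=(w,v)$ with $v\in\cV$ we define
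$$
J^0Y=Z^0*w+v,\qquad JY=Z*w+v .
$$
Since $\|J-J^0\|\le C\delta$, the map $J$ is an isomorphism onto $L_2(\Xi)$ for small $\delta$. We introduce the {\bf energy norm}
$$
\mathcal N(Y)^2=\|\rho w\|^2+\|(1+|\omega|)v\|^2,\qquad \rho(p)^2=\eta+\varepsilon^{-2}|p|^2
$$
(for $\eta=0$ it may be only a seminorm). For $p\in P$ put
\begin{equation}\label{d}
d_p(m)=\omega(p+m)-\omega(m)=-\frac{2p\cdot m+|p|^2}{\varepsilon},\qquad |d_p(m)|\le2\la m\frac{|p|}\varepsilon .
\end{equation}
This bound shows that $\omega JY\in L_2$ exactly when $\mathcal N(Y)<\infty$. On such pairs we consider the Hermitian forms $B$ and $B^0$ given by
\begin{align*}
B(Y,Y)&=\|\omega JY\|^2+(V*JY,JY)+\eta\|JY\|^2,\\
B^0(Y,Y)&=\|\omega J^0Y\|^2+(V^0*v,v)+\eta\|J^0Y\|^2 .
\end{align*}
Thus $B$ is the form of $L_U+\eta$ in the coordinates $Y$.

\begin{lemma}\label{L:B0}
$B^0(Y,Y)\ge c\,\mathcal N(Y)^2$.
\end{lemma}

\begin{proof}
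We have
$$
B^0(Y,Y)=(Tv,v)+\|\omega J^0Y\|^2_{L_2(P+R)}+\eta\|J^0Y\|^2 .
$$
By Lemma \ref{L:gap} the first term controls $\|v\|^2$. Hence it controls $(\Omega v,v)$ and $\|\omega v\|^2$ as well. The first two terms then control $\|\omega(Z^0*w)\|^2$. By \eqref{d} and part 4 of Lemma \ref{L:M}, for small $\varepsilon$ we have
$$
\sum_{r\in R}\omega(p+r)^2|\mathbf r\cdot w(p)|^2\ge c\,\varepsilon^{-2}|p|^2|w(p)|^2 .
$$
The last term controls $\eta\|w\|^2$, since $Z^0*w\perp v$.
\end{proof}

The form $B-B^0$ couples only points that differ by an element of $M$. The next lemma estimates its matrix entries.

\begin{lemma}\label{L:kernel}
There is $\gamma:M\to[0,\infty)$ with $\sum_ne^{\sigma\|n\|}\gamma(n)\le C\delta$ such that the entries of the $vv$, $vw$ and $ww$ blocks of $B-B^0$ are bounded, respectively, by
$$
\gamma(\xi-\xi'),\qquad \gamma(\xi-p)\,(1+|\omega(\xi)|)\,\rho(p),\qquad \gamma(p-p')\,\rho(p)\rho(p').
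$$
\end{lemma}

\begin{proof}
The $vv$ block is the convolution with $V-V^0$, and the bound is clear.

Let $\xi=p+m$. By \eqref{deriv}, the $vw$ entry of $B$ at $(\xi,p)$ is
\begin{equation}\label{vw}
\big(\omega(\xi)^2-\omega(m)^2+\eta\big)Z_m+E_m\mathbf m .
\end{equation}
Since $\omega(m)Z^0_m=0$, the entry of $B-B^0$ is
$$
\big(d_p(m)(\omega(\xi)+\omega(m))+\eta\big)(Z_m-Z^0_m)+E_m\mathbf m .
$$
The bound follows from \eqref{hyp}, \eqref{d} and $\eta\le\rho(p)$.

For the $ww$ block write $\xi=p+m=p'+m'$ and $n=p-p'=m'-m$. We have
$$
\omega(\xi)^2-\omega(m')^2=d_{p'}(m')\big(d_p(m)+\omega(m)+\omega(m')\big).
$$
So by \eqref{vw} the entry of $B$ at $(p,p')$ is the $6\times6$ matrix $S_0+S_1$, where
\begin{align*}
S_0(p,p')&=\sum_m\big(d_p(m)d_{p'}(m')+\eta\big)\bar Z_m\otimes Z_{m'},\\
S_1(p,p')&=\sum_md_{p'}(m')\big(\omega(m)+\omega(m')\big)\bar Z_m\otimes Z_{m'}+\sum_mE_{m'}\bar Z_m\otimes\mathbf m'.
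\end{align*}
The entry of $B^0$ is $S_0$ with $Z$ replaced by $Z^0$, and the difference of the two has the required bound.

It remains to estimate $S_1$. Since $\|\omega U\|_\sigma\le\delta$, we have
$$
|S_1(p,p')|\le\gamma_1(n)\Big(\frac{|p'|}\varepsilon+\eta\Big),\qquad \sum_n\la ne^{\sigma\|n\|}\gamma_1(n)\le C\delta,
$$
and we may take $\gamma_1$ even. The kernels $S_0+S_1$ and $S_0$ are Hermitian, hence so is $S_1$. Therefore $|p'|$ can be replaced here by $\min\{|p|,|p'|\}$. If $n\ne0$, part 3 of Lemma \ref{L:M} gives $\max\{|p|,|p'|\}\ge(2\|n\|)^{-1}$. Hence
$$
\frac{\min\{|p|,|p'|\}}\varepsilon+\eta\le\frac{2\|n\|\,|p|\,|p'|}{\varepsilon}+\eta\le2\la n\rho(p)\rho(p').
$$
If $n=0$, we use that $\omega(m)\bar Z_m\otimes Z_m=\omega(m)|U_m|^2\,\mathbf m\otimes\mathbf m$ is even in $m$. The part of $d_p(m)$ linear in $m$ cancels, and $|S_1(p,p)|\le C\delta(|p|^2/\varepsilon+\eta)\le C\delta\rho(p)^2$.
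\end{proof}

For $\Xi=M$ and $\ell>0$ we define a bounded weight. We put $\varphi(\xi)=\min\{\sigma\|\xi\|,\ell\}$ outside $P+R$, and $\varphi(p+r)=\varphi(p)$ on the clusters. We write $e^\varphi Y=(e^\varphi w,e^\varphi v)$.

\begin{corollary}\label{C:coer}
There are absolute constants $\delta,\sigma_0>0$ such that \eqref{hyp} with $\sigma\le\sigma_0$ implies
\begin{align}
B(Y,Y)&\ge c\,\mathcal N(Y)^2&&\text{for every }\Xi,\label{coer}\\
\re B(Y,e^{2\varphi}Y)&\ge c\,\mathcal N(e^\varphi Y)^2&&\text{for }\Xi=M.\label{coerw}
\end{align}
\end{corollary}

\begin{proof}
The weight is constant on clusters, so $e^\varphi$ preserves $\cV$ and commutes with $J^0$. Also $|\varphi(\xi)-\varphi(\xi')|\le\sigma(\|\xi-\xi'\|+4)$. As $V^0$ is a trigonometric polynomial,
$$
|B^0(Y,e^{2\varphi}Y)-B^0(e^\varphi Y,e^\varphi Y)|\le C\sigma\|e^\varphi v\|^2.
$$
By Lemma \ref{L:kernel} and the Young inequality, $|(B-B^0)(Y,e^{2\varphi}Y)|\le C\delta\,\mathcal N(e^\varphi Y)^2$. Now \eqref{coerw} follows from Lemma \ref{L:B0}. The same argument with $\varphi=0$ gives \eqref{coer}.
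\end{proof}

We fix these $\delta$ and $\sigma_0$.

\subsection{The Newton method}

We call $U$ {\bf icosahedral} if it is real and $U_{gm}=\chi_g(m)U_m$ for all $g\in I$, $m\in M$. By Lemma \ref{L:sym}, $U^0$ is icosahedral.

\begin{lemma}\label{L:step}
Let $0<\sigma'<\sigma\le\sigma_0$ and $0<\kappa\le\delta^3$. Let $U$ be icosahedral, with $\tn{U-U^0}_\sigma+|b|\le\delta$ and $\|F(U)\|_\sigma\le\kappa$. Then there is an icosahedral $h$ such that
$$
\tn h_{\sigma'}\le C(\sigma-\sigma')^{-9}\kappa^{2/3},\qquad \|F(U+h)\|_{\sigma'}\le C(\sigma-\sigma')^{-27}\kappa^{4/3}.
$$
\end{lemma}

\begin{proof}
Take $\Xi=M$ and $\eta=\kappa^{2/3}$, so that \eqref{hyp} holds. By \eqref{coer} the self-adjoint operator $L_U+\eta$ is at least $c\eta$. Put $h=-(L_U+\eta)^{-1}E$. The maps $W_m\mapsto\bar\chi_g(m)W_{gm}$ and $W_m\mapsto\bar W_{-m}$ respect products of functions, commute with $\omega$ and fix $U$. Hence they fix $h$, so $h$ is icosahedral.

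Write $h=JY$. By \eqref{coerw},
$$
c\,\mathcal N(e^\varphi Y)^2\le|(E,Je^{2\varphi}Y)|\le C\kappa\|e^\varphi v\|+\sum_{p\in P}e^{2\varphi(p)}|G_p|\,|w(p)|,\qquad G_p=\sum_m\bar Z_mE_{p+m}.
$$
Here $\sum_p\la pe^{\sigma\|p\|}|G_p|\le C\kappa$. Moreover, $G_0=0$. Indeed, the linear terms of $F$ contribute zero by parity. The term $U^j$ contributes a multiple of
$$
\sum_{m_0+\dots+m_j=0}\mathbf m_0\,U_{m_0}\cdots U_{m_j},
$$
which vanishes after symmetrization. For $p\ne0$ we have $\rho(p)\ge|p|\ge\|p\|^{-1}$. Therefore $\mathcal N(e^\varphi Y)\le C\kappa$.

Let $\ell\to\infty$. Since $\rho\ge\kappa^{1/3}$, we get
$$
|w(p)|\le C\kappa^{2/3}e^{-\sigma\|p\|},\qquad (1+|\omega(\xi)|)\,|v(\xi)|\le C\kappa e^{-\sigma\|\xi\|}.
$$
By \eqref{d}, $1+|\omega(p+m)|\le C\la m(1+|\omega(m)|)$. Hence $(1+|\omega(\xi)|)\,|h(\xi)|\le C\kappa^{2/3}e^{-\sigma\|\xi\|}$. Summation over a lattice of rank six gives the first estimate. The second one follows from $F(U+h)=-\eta h+(3U-b)h^2+h^3$.
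\end{proof}

\begin{theorem}\label{T:exist}
There are $\alpha_0,b_0,\sigma,C>0$ such that for all $0<\alpha<\alpha_0$ and $|\beta|\le b_0\sqrt\alpha$ the equation \eqref{stat} has a real analytic solution in $\R^3$ of the form
$$
u(x)=\sum_{m\in M}u_me^{im\cdot x},\qquad \Big\|\sqrt{\frac\mu\alpha}\,u-U^0\Big\|_\sigma\le C\Big(\alpha+\frac{|\beta|}{\sqrt\alpha}\Big)^{2/3}.
$$
It satisfies $u_{gm}=\chi_g(m)u_m$ for $g\in I$. In particular, the intensities $|u_m|^2$ have full icosahedral symmetry. The frequencies of $u$ generate $M$, and $u$ has no nonzero period.
\end{theorem}

\begin{proof}
We start with the icosahedral trigonometric polynomial
$$
U^{(0)}=U^0-\sum_{m\in M\setminus R}\omega(m)^{-2}\big((U^0)^3\big)_me^{im\cdot x}.
$$
It is well defined by part 1 of Lemma \ref{L:M}. We have $\|U^{(0)}-U^0\|_{\sigma_0}\le C\varepsilon^2$ and $\tn{U^{(0)}-U^0}_{\sigma_0}\le C\varepsilon$. By \eqref{amp},
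$$
\|F(U^{(0)})\|_{\sigma_0}\le\kappa_0:=C(\varepsilon^2+|b|).
$$

Put $\sigma_j=\frac12(1+2^{-j})\sigma_0$ and $\kappa_j=2^{-81j}\kappa_0$. We apply Lemma \ref{L:step} repeatedly, with $\sigma_j$, $\sigma_{j+1}$ and $\kappa_j$, and set $U^{(j+1)}=U^{(j)}+h^{(j)}$. For small $\kappa_0$ it gives
$$
\tn{h^{(j)}}_{\sigma_{j+1}}\le C2^{-45j}\kappa_0^{2/3},\qquad \|F(U^{(j+1)})\|_{\sigma_{j+1}}\le C\kappa_0^{1/3}\kappa_j\le\kappa_{j+1}.
$$
So the hypotheses of the lemma persist if $\varepsilon$ and $|b|$ are small. The limit $U$ solves \eqref{F} and satisfies
\begin{equation}\label{final}
\|U-U^0\|_{\sigma_0/2}\le C\kappa_0^{2/3},\qquad \tn{U-U^0}_{\sigma_0/2}+|b|\le\delta .
\end{equation}
Put $u=\varepsilon U$. All the coefficients $u_r$, $r\in R$, are nonzero. A period $y$ of $u$ would satisfy $y\cdot M\subset2\pi\mathbb Z$, so $y=0$ by the density of $M$.
\end{proof}

\begin{remark}
For a quartet $D$, the product $\prod_{r\in D}u_r$ is the same for all uniform limits of translates of $u$, and it is not real. Hence $u(-x)$ is not such a limit, so the quasicrystal is chiral. No such limit is invariant under $I$ either, since a half-turn taking $r$ to $-r$ would make the coefficient at $r$ real. Thus the space group is one of the nonsymmorphic icosahedral groups listed in \cite{RWM}, and $u$ lies outside the classes of invariant functions used in \cite{MRRZ}.
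\end{remark}

\section{Stability}\label{S:stab}

Let $u$ be the solution from Theorem \ref{T:exist}. The linearization of \eqref{SH} at $u$ is $h_t=-Ah$, where
$$
A=(\Delta+1)^2-\alpha-2\beta u+3u^2 .
$$

\begin{theorem}\label{T:lin}
There is an absolute constant $c>0$ such that for all $h\in W_2^2(\R^3)$
\begin{equation}\label{sob}
\int_{\R^3}\Big(|\Delta h+h|^2+(3u^2-2\beta u-\alpha)|h|^2\Big)dx\ge c\,\alpha\|h\|_{L_6}^2 .
\end{equation}
In particular, the spectrum of $A$ in $L_2(\R^3)$ lies in $[0,\infty)$. Moreover, the mean value of $\bar hAh$ is nonnegative for every trigonometric polynomial $h$ with arbitrary frequencies in $\R^3$.
\end{theorem}

\begin{proof}
On the Fourier side $A=\varepsilon^2L_U$. By \eqref{final}, the assumption \eqref{hyp} holds with $\eta=0$. The last statement follows from \eqref{coer} on the cosets of $M$.

Now take $\Xi=\R^3$ and write $\hat h=JY$. In the physical space this means $h=z\cdot\check w+\check v$, where $z=\sum Z_me^{im\cdot x}$ is bounded. By the Sobolev inequality,
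$$
\|h\|_{L_6}\le C\big(\|\nabla\check w\|_{L_2}+\|\nabla\check v\|_{L_2}\big)\le C\,\mathcal N(Y),
$$
and \eqref{sob} follows from \eqref{coer}.
\end{proof}

\begin{theorem}\label{T:nonlin}
Let $\mathcal X=L_{6/5}(\R^3)\cap L_\infty(\R^3)$. There are $\nu,C>0$, depending on $\alpha$ and $\beta$, with the following property. For every real $h_0$ with $\|h_0\|_{\mathcal X}\le\nu$, the bounded mild solution of \eqref{SH} with initial value $u+h_0$ exists for all $t>0$. It has the form $u+h(t)$, where
$$
\|h(t)\|_{L_2}\le\frac{C\|h_0\|_{\mathcal X}}{(1+t)^{1/2}},\qquad \|h(t)\|_{L_\infty}\le\frac{C\|h_0\|_{\mathcal X}}{1+t}.
$$
\end{theorem}

\begin{proof}
By \eqref{sob} and the spectral theorem, $\|e^{-tA}\|_{L_2\to L_6}\le Ct^{-1/2}$. By duality the same bound holds from $L_{6/5}$ to $L_2$. Hence $\|e^{-tA}\|_{L_{6/5}\to L_6}\le Ct^{-1}$.

For $0<t\le2$ the kernel of $e^{-t(\Delta+1)^2}$ is bounded in $L_1$ and is $O(t^{-1/8})$ in $L_{6/5}$. The potential in $A$ is bounded. So by the Duhamel formula $e^{-tA}$ is bounded in every $L_p$ for $t\le2$, and $e^{-A}$ maps $L_6$ to $L_\infty$. Altogether,
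\begin{equation}\label{decay}
\|e^{-tA}g\|_{L_2}\le\frac{C\|g\|_{\mathcal X}}{(1+t)^{1/2}},\qquad \|e^{-tA}g\|_{L_6\cap L_\infty}\le\frac{C\|g\|_{\mathcal X}}{1+t}.
\end{equation}

We solve the equation
\begin{equation}\label{duh}
h(t)=e^{-tA}h_0+\int_0^te^{-(t-s)A}n(h(s))\,ds,\qquad n(h)=(\beta-3u)h^2-h^3,
\end{equation}
in the space with the norm
$$
[h]=\sup_{t\ge0}\Big((1+t)^{1/2}\|h(t)\|_{L_2}+(1+t)\|h(t)\|_{L_6\cap L_\infty}\Big).
$$
Interpolation gives $\|h(s)\|_{L_{12/5}}\le\|h(s)\|_{L_2}^{3/4}\|h(s)\|_{L_6}^{1/4}\le[h](1+s)^{-5/8}$. So for $[h],[\tilde h]\le1$ we have
$$
\|n(h(s))-n(\tilde h(s))\|_{\mathcal X}\le C\big([h]+[\tilde h]\big)[h-\tilde h]\,(1+s)^{-5/4}.
$$
Also, $\int_0^t(1+t-s)^{-a}(1+s)^{-5/4}ds\le C(1+t)^{-a}$ for $a=\frac12$ and $a=1$. By \eqref{decay}, for small $\nu$ the right-hand side of \eqref{duh} is a contraction on a ball of radius $C\|h_0\|_{\mathcal X}$.
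\end{proof}

\begin{remark}
For $\beta=0$ and $\alpha\to0$, the energy of $u$ per unit volume is $-\frac{15}{2\mu}\alpha^2\approx-0.111\,\alpha^2$ to leading order. For rolls it is $-\alpha^2/6$. So the quasicrystal is dynamically stable although rolls have lower energy.
\end{remark}

\section{Appendix}

\subsection{Reduction modulo primes}

Let $\fp$ be a prime of $\cO$ with residue field $\mathbb F_N$. We identify $\fp$ with a generator. As noted in the proof of Lemma \ref{L:M}, the half-discriminant of the form $|x|^2$ on $M$ is a unit. So the equation $|x|^2\equiv0$ defines a nonsingular conic $C_\fp$ in the projective plane of $M/\fp M$, also for $\fp=2$. It has $N+1$ points, no three of which are collinear.

For a heavy vector $q$, the number $|q|^2$ equals one of the primes $2$, $3$, $\sqrt5$ up to a unit. We call this prime the {\bf type} of $q$. A vector of type $\fp$ defines a point of $C_\fp$. Heavy vectors of types $2$, $3$, $\sqrt5$ are sums of two roots of one frame, one hexagon, one decagon, respectively. Accordingly they form $5$, $10$ and $6$ {\bf families}. Two non-parallel vectors of one family span a symmetric plane.

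\begin{lemma}\label{L:fam}
Let $\fp\in\{2,3,\sqrt5\}$. All vectors of a family of type $\fp$ define the same point of $C_\fp$. This gives an $I$-equivariant bijection between these families and $C_\fp$.
\end{lemma}

\begin{proof}
For a frame, the first statement follows from $e_1+e_2\equiv e_1-e_2$ and $\tau(e_1+e_2)\equiv\tau^2(e_2+e_3)$ modulo $2M$. On the $\cO$-span of a hexagon or a decagon, the form $2x\cdot y$ has determinant $3$ or $3-\tau$. So modulo $\fp$ the binary form $|x|^2$ is nonzero and degenerate, and it has only one isotropic direction.

The stabilizers of families are maximal subgroups of $I$. Hence the map to $C_\fp$ is injective or constant. If it were constant, its value $v$ would be fixed by all reflections $x\mapsto x-2(x\cdot r)r$. Roots are not isotropic, so $2v\cdot r\equiv0$ for all $r$, and $v$ would be a singular point. Thus the map is injective, and it is onto since $N+1=5,10,6$.
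\end{proof}

\subsection{Proof of Lemma \ref{L:geom}}

For $x\in X$ let $S=\{q\in\cS:x-q\in X\}$. The linear function $\lambda(q)=2x\cdot q$ satisfies
\begin{equation}\label{lambda}
\lambda(q)=|q|^2,\qquad q\in S.
\end{equation}
In particular, no two vectors of $S$ are parallel. There is no vector $2r$ in $S$, since this would force $x=r\in M$. Let $S$ contain $h$ heavy and $l$ light vectors. Then \eqref{deg} reads
\begin{equation}\label{hl}
h+l/\tau\le3+1/\tau .
\end{equation}
This is clear if $|X|\le4$, so we assume $|X|\ge5$. We are free to apply symmetries of $R$.

The vectors of $\cS$ parallel to a given plane are the differences of roots at equal height above it. For example, the heavy vectors in the plane $x_3=0$ are
\begin{equation}\label{plane2}
(\pm1,\pm1),\qquad(\pm\tau^{-1},\pm\tau),\qquad(\pm\tau,\pm1),\quad(\pm1,\pm\tau^{-1}),
\end{equation}
of types $2$, $3$, $\sqrt5$, $\sqrt5$.

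\medskip
{\bf Case 1: $X$ contains two opposite points $\pm x$.} Then $2x\in M\setminus2M$ defines a point of $C_2$. By Lemma \ref{L:fam} we may assume that it is the point $e_1+e_2$. Since $2M\subset\cO^3$, we get $2X\subset\cO^3$. By Lemma \ref{L:M}, $2X$ consists of odd permutations of $(\pm\tau,\pm1,\pm\tau^{-1})$.

Modulo $2\cO^3$, the three odd permutations are the three nonzero vectors of a line different from $2M/2\cO^3$. So only one of them occurs, and we may assume $X\subset\{\frac12(\pm1,\pm\tau,\pm\tau^{-1})\}$. The edges of this box are light. By \eqref{plane2} and its cyclic permutations, the face diagonals are not in $\cS$. Thus $h=0$ and $l\le3$.

\medskip
{\bf Case 2: $X$ is not coplanar and contains no opposite points.} We show that this contradicts $|X|\ge5$. The argument is in the spirit of Kneser's neighbouring lattices \cite{Kneser}.

The equations $2x\cdot m=|m|^2$ for three independent differences $m=x-y\in M$ show that $X\subset K^3$. Also $2x\cdot y=2-|x-y|^2\in\cO$ for $x,y\in X$. Therefore the unit vectors in the $\cO$-span of $X$ form a set $\Phi$ which is invariant under its own reflections. It is finite, since it lies in $M+\cO x$ and the conjugate vectors also have unit length.

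By the classification of finite reflection groups \cite[Ch.~2]{Hum}, and since the doubled cosines lie in $\cO$, the type of $\Phi$ is $H_3$, $A_3$, $A_1\times A_2$, $A_1\times I_2(5)$ or $A_1^3$. The last type would give $|X|\le3$. For the three middle types, the determinant $\det(2r^i\cdot r^j)$ of simple roots is $4$, $6$, $2(3-\tau)$. It must be $8$ times a square in $K$, but $2$, $3$ and $3-\tau$ are not squares. So $\Phi=gR$ for an orthogonal matrix $g$ over $K$.

Put $Y=g^{-1}X$ and $M'=g^{-1}M$. Then $Y\subset R$ spans $M$ over $\cO$. The differences of points of $Y$ lie in $M'$, while the points themselves do not. By part 2 of Lemma \ref{L:M} applied to $M'$, there is $v'\in M'$ such that $2v'\cdot y\notin\cO$ for $y\in Y$. This number modulo $\cO$ does not depend on $y$. Multiplying $v'$ by an element of $\cO$, we may assume that its denominator is a prime $\fp$.

Put $v=\fp v'$. Then $v\in M$, again by part 2 of Lemma \ref{L:M}, and $\fp$ divides $|v|^2$. The linear function
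$$
\ell(m)=2v\cdot m \bmod\fp,\qquad m\in M,
$$
is constant and nonzero on $Y$. In particular, $v$ defines a point of $C_\fp$.

Take four non-coplanar points of $Y$, and let $\Theta$ be twice the determinant of their differences from one of them. These differences lie in $\ker\ell$, so $\Theta$ is a nonzero multiple of $\fp$. A tetrahedron inscribed in the unit sphere has volume at most $8/(9\sqrt3)$. This applies to the conjugate points as well, so
$$
N\le|\Theta\Theta^*|\le\Big(\frac{12\cdot8}{9\sqrt3}\Big)^2<38 .
$$
Thus $N\in\{4,5,9,11,19,29,31\}$. Below we consider $v$ up to $I$ and up to a scalar factor.

Let $N=4$. By Lemma \ref{L:fam} we may take $v=e_1+e_2$, and then $\ell(r)=2r_3\bmod2$. A nonzero level set of $\ell$ in $R$ consists of four opposite pairs, so $|Y|\le4$.

Let $N=9$ or $N=5$. By Lemma \ref{L:fam} we may take $v=(1,1,1)$ or $v=(1,\tau,0)$. The values of $v\cdot r$ are $0,\pm1,\pm\tau,\pm\tau^{-1}$ in the first case and $0,\pm1,\pm\tau$ in the second. They are distinct modulo $\fp$, so $Y$ is coplanar.

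Let $N\ge11$. The conic has fewer than $60$ points, so $v$ is an eigenvector of a rotation in $I$ of order $d\in\{2,3,5\}$. The axes are not isotropic modulo $\fp$. Hence the eigenvalue is a primitive $d$-th root of unity $\vartheta\in\mathbb F_N$. For $d=3,5$, this rotation and $-1$ generate a group with $15/d$ orbits in $R$. On each orbit $\ell$ is zero or injective, so $Y$ meets it at most once.
\begin{itemize}
\item If $d=5$, then $|Y|\le3$.
\item If $d=3$, then $N=19$ or $31$, and we may take $v=(1,\vartheta,\vartheta^2)$. The set $Y$ must meet all five orbits, which requires $\ell(r_0)^6=\ell(e_1)^6$. The conjugation followed by a transposition of coordinates preserves $R$, so it is enough to check one prime for each $N$. For $N=19$, $\tau=5$, $\vartheta=7$, we get $\ell(e_1)/\ell(r_0)=-2$, and $(-2)^6=7\ne1$. For $N=31$, $\tau=13$, $\vartheta=5$, we get $\ell(r_0)/\ell(e_1)=4$, and $4^6=4\ne1$.
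\item If $d=2$, we may take $v=(1,j,0)$ with $j^2=-1$. So $N=29$, and we take $\tau=6$, $j=12$. On the eight opposite pairs of nonzero projections $(r_1,r_2)$, the function $\ell$ takes the distinct values $\pm2,\pm5,\pm11,\pm6,\pm3,\pm1,\pm10,\pm9$. Hence $|Y|\le2$.
\end{itemize}
So Case 2 does not occur.

\medskip
{\bf Case 3: $X$ lies in a plane $x+\mathcal P$.} We use two observations.

(A) If $\lambda(q)=2r\cdot q$ on $\mathcal P$ for some root $r$, then the first alternative of the lemma holds. Indeed, for $x-m\in X$ the vector $r-m\in M$ has unit length, so it is a root. In particular, this happens if $x$, $x-q$, $x-q'$ is a translate of a triple of roots for two different $q,q'\in S$. From now on we assume that we are not in this situation.

(B) If $S$ contains vectors $q,q'$ from two different families of the same type $\fp$, then $S$ is contained in these two families. Indeed, $q$ and $q'$ are independent modulo $\fp$ by Lemma \ref{L:fam}. So any $q''\in S$ is a linear combination of them whose coefficients have denominators prime to $\fp$. By \eqref{lambda}, $\fp$ divides $|q''|^2$. Thus $q''$ is heavy of type $\fp$. Its point in $C_\fp$ is collinear with those of $q$ and $q'$, and so coincides with one of them.

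\smallskip
\emph{The plane $\mathcal P$ is not symmetric.} It contains at most one light direction, and at most one direction from each family. By (B), either $|S|=2$ or each type occurs at most once. So $h\le3$ and $l\le1$, and \eqref{hl} holds.

\smallskip
\emph{The plane $\mathcal P$ is orthogonal to $e_3$.} Here $l\le2$, and by \eqref{plane2} there are two directions of each type. Two vectors of type $2$ in $S$ are sides of the square of roots, which is excluded by (A). The two directions of type $3$, or of type $\sqrt5$, belong to different families. If both occur, then $|S|=2$ by (B).

So \eqref{hl} can fail only if $l=2$ and each type occurs once. Then $\lambda(e_1),\lambda(e_2)\in\{\pm1,\pm\tau^{\pm1}\}$ and $\pm\lambda(e_1)\pm\lambda(e_2)=2$. Hence both values are $\pm1$. But then $|\lambda|\le\sqrt5<3$ on the vectors of type $3$, contrary to \eqref{lambda}.

\smallskip
\emph{The plane $\mathcal P$ is orthogonal to $(1,1,1)$.} Here $l\le3$. The roots with $r_1+r_2+r_3=0$ form a hexagon. Those with sum $\tau^{\pm1}$ form triangles with light sides. Those with sum $1$ are $e_1,e_2,e_3$ and the cyclic permutations of $\frac12(\tau,1,-\tau^{-1})$. These are two orthonormal triples from different frames, and the differences between the two triples are light.

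So the heavy vectors in $\mathcal P$ are the sides of three equilateral triangles of roots, one of type $3$ and two of type $2$. Two sides of the same triangle cannot both belong to $S$. At the angle $120^\circ$ they would give two points of $X$ at distance at least $\sqrt6$, and the angle $60^\circ$ is excluded by (A). By (B), either $|S|=2$ or each type occurs at most once.

Thus \eqref{hl} can fail only if $l=3$ and both types occur. Take three roots in $\mathcal P$ with zero sum. The values of $\lambda$ on them belong to $\{\pm1,\pm\tau^{\pm1}\}$ and add up to zero. So they are $\pm(\tau,-1,-\tau^{-1})$ in some order. No two of them differ by $3$, so type $3$ does not occur.

\smallskip
\emph{The plane $\mathcal P$ is orthogonal to $(1,\tau,0)$.} The roots form the decagon in $\mathcal P$ and two opposite pairs of regular pentagons, with sides $\tau^{-1}$ and $1$. There are five light directions in $\mathcal P$. There are also five heavy directions, with lengths $s_0$ and $\tau s_0$. Here $s_0=\sqrt{3-\tau}$ is the side of the two pentagons inscribed in the decagon. We show that $h\le2$ and $l\le2$, which implies \eqref{hl}.

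Suppose that $S$ contains three directions from one of these two groups. Let $n_j$ be unit vectors of this group spaced by $36^\circ$, so that $n_{j+5}=-n_j$. The numbers $t_j=\lambda(n_j)$ satisfy
$$
t_{j-1}+t_{j+1}=\tau t_j,\qquad t_{j-2}+t_{j+2}=\tau^{-1}t_j .
$$
The three directions have indices $j-1,j,j+1$ or $j-2,j,j+2$ modulo $5$. By \eqref{lambda}, the corresponding numbers $|t_i|$ are lengths of vectors of $S$. So their ratios are powers $\tau^a$, with $|a|\le2$ for the light group and $|a|\le1$ for the heavy one.

A relation $\pm\tau^a\pm\tau^{a'}\pm\tau^{a''}=0$ forces the exponents to be three consecutive integers. Hence, up to a factor and reversal,
$$
(t_{j-1},t_j,t_{j+1})\in\{(1,\tau,\tau),\,(\tau^2,1,-1)\}\quad\text{or}\quad(t_{j-2},t_j,t_{j+2})\in\{(\tau,1,-1),\,(\tau^2,\tau^2,-1)\}.
$$
It follows that some five consecutive numbers $t_i$ are
$$
s\,(0,1,\tau,\tau,1)\qquad\text{or}\qquad(\tau^{-1},\tau,2,\tau,\tau^{-1}).
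$$
In the first sequence $s\in\{\tau^{-1},1\}$ for the light group and $s=s_0$ for the heavy one. The second sequence occurs only for the light group. These are the values of $2r\cdot n_i$, where $r$ is a vertex of a pentagon of roots with side $s$, or of the decagon, respectively. This is excluded by (A), and the proof is complete. \hfill$\square$

\end{document}
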